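\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{theorem}

\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\trdeg}{trdeg}

\begin{document}
\title{Resolution of singularities reduces to isolated singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Grothendieck's resolution conjecture for quasi-excellent schemes, in the form of one blow-up centered in the singular locus, is equivalent to its special case for complete normal local domains with an isolated singularity. The reduction does not raise the dimension and assumes no embedded resolution. As a corollary, varieties of characteristic $p$ can be resolved as soon as affine varieties with a single singular point can. The proof adjoins $p$-power roots in order to resolve a family of slices uniformly, and then contracts the singular locus.
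\end{abstract}
\maketitle

\section{Introduction and Preliminaries}

Grothendieck conjectured that every reduced quasi-excellent Noetherian scheme has a resolution of singularities \cite[7.9.6]{EGAIV}. The strongest result valid in all characteristics is the following \cite[Theorem 1.1]{CP19}.

\begin{theorem}[Cossart--Piltant]\label{thm-CP}
Let $X$ be a reduced, separated, quasi-excellent Noetherian scheme of dimension at most three. There is a proper birational morphism $X'\to X$, with $X'$ regular, that is an isomorphism over the regular locus of $X$.
\end{theorem}

Surfaces had been treated by Lipman \cite{Lip78}, and schemes over $\mathbb{Q}$ of any dimension by Hironaka \cite{Hir64} and Temkin \cite{Tem08,Tem12}. In higher dimension and positive residue characteristic one has alterations \cite{dJ96}, and one can reduce to Cohen--Macaulay schemes \cite{Fal78,Kaw00,Ces21}. For schemes of finite type over an infinite field or a mixed characteristic discrete valuation ring, MacBrough recently obtained models that are both normal and Cohen--Macaulay \cite{Mac26}.

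A basic question is whether the conjecture is a local problem. Noetherian induction gives only a partial answer. It reduces the conjecture to resolving every blow-up of a local scheme whose singularities lie in the closed fiber \cite[Section 2.3]{Tem08}. Such a blow-up is not affine, its singular locus can have codimension two, and resolutions of its local rings need not glue.

In this paper we show that the problem is local, and that isolated singularities are enough. For a normal integral Noetherian scheme $X$, call a nonzero coherent ideal $J\subseteq\cO_X$ a \emph{resolving ideal} if $V(J)\subseteq\Sing X$ and $\Bl_JX$ is regular.

\begin{theorem}[=Theorem \ref{thm-main}]\label{thm-intro}
Let $1\le d\le\infty$. The following are equivalent.
\begin{enumerate}
\item Every normal integral quasi-excellent Noetherian scheme of dimension at most $d$ has a resolving ideal.
\item Every complete Noetherian normal local domain of dimension at most $d$, with positive residue characteristic and regular punctured spectrum, has a resolving ideal.
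\end{enumerate}
\end{theorem}

The ideals in (2) need not be functorial or compatible with each other, and their exceptional divisors are arbitrary. Principalization and embedded resolution are not assumed in any dimension. We obtain the following two consequences.

\begin{corollary}[=Corollary \ref{cor-varieties}]
Every normal variety of dimension at most $d$ over a field of characteristic $p>0$ has a resolving ideal if and only if this holds for the affine ones with exactly one singular point.
\end{corollary}

\begin{corollary}[=Corollary \ref{cor-four}]
Suppose that every four-dimensional complete Noetherian normal local domain with positive residue characteristic and regular punctured spectrum has a resolving ideal. Then every reduced quasi-excellent Noetherian scheme of dimension four has a projective resolution that is an isomorphism over its regular locus.
\end{corollary}

Our method is not to resolve a component $Z$ of the singular locus, but to contract it. Suppose $Z$ has dimension $r\ge1$ and lies in a closed fiber. Hypersurfaces $g_1,\dots,g_r$ of large degree meet $Z$ in finitely many points, and near each of these points they cut out an isolated singularity. We resolve it by an ideal $\fa$ and blow up $(g_1,\dots,g_r)+\fa^N$. After this, $Z$ can be contracted to dimension less than $r$. The complexity of $\fa^N$ must stay bounded as the degree grows. Since generic smoothness fails, we get this bound by resolving one generic slice after adjoining all $p$-power roots of its parameters.

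Several ingredients have precedents. The Noetherian induction is that of \cite{Hir64,Tem08}. Blow-ups of a subscheme together with a high power of another ideal go back to N\'eron, and related centers are used in \cite{Fal78,Kaw00,Ces21,Tem23}. The contraction is a relative form of the classical degeneration of a projective variety to the cone over a linear section. Lemma \ref{lem-coordinates} is a general position argument of the kind used for local Bertini theorems \cite{Fle77}.

\begin{remark}
We do not prove the resolution conjecture itself. We do not know whether (2) holds for any $d\ge4$. The residue fields in (2) may be imperfect, and we make no claim about normal crossings.
\end{remark}

In Section 2 we construct the uniformly resolved slices. Section 3 contains the contraction and the proof of Theorem \ref{thm-intro}, and Section 4 contains the corollaries.

\subsection{Excellent rings and blow-ups}
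Normal quasi-excellent schemes are excellent \cite[Section 2]{Ces21}. The \emph{codimension} of a point is the dimension of its local ring. Let $A$ be an excellent local domain of dimension $d$ with residue field $\kappa$, and let $Y\to\Spec A$ be proper and birational with $Y$ integral. By the dimension formula, a point $y$ of the closed fiber has codimension $d-\trdeg_\kappa k(y)$.

If $X$ is normal and excellent and $f\colon Y=\Bl_JX\to X$, then $f_*(J^m\cO_Y)=J^m$ for $m\gg0$. The normalization $Y^\nu$ is also a blow-up of $X$, along an ideal with the same zero set as $J$, namely the direct image of $J^m\cO_{Y^\nu}$ for $m\gg0$. We also use the following two facts.
\begin{enumerate}
\item[(F1)] Suppose a filtered system of Noetherian local rings has flat local transition maps, each extending the maximal ideal to the maximal ideal. Then its colimit is Noetherian local, and the maps to it have the same two properties \cite[$0_{\mathrm{III}}$, 10.3.1.3]{EGAIII}.
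\item[(F2)] A flat local map of Noetherian local rings with quasi-excellent source and geometrically regular closed fiber is regular \cite{And74}.
\end{enumerate}

\subsection{Adjoining roots}
For $f=(f_1,\dots,f_r)$ in a ring $R$, write
\[R[f^{1/q}]=R[y_1,\dots,y_r]/(y_1^q-f_1,\dots,y_r^q-f_r).\]
All modules of differentials are taken over $\mathbb{Z}$.

\begin{lemma}\label{lem-roots}
Let $(R,\m,k)$ be a Noetherian local ring with $\operatorname{char}k=p>0$.
\begin{enumerate}
\item If $R$ is regular and the $df_i$ are linearly independent in $\Omega_R\otimes k$, then $R[f^{1/p}]$ is regular.
\item If $R[f^{1/p}]$ is regular and $f_i-b_i^p\in\m$ for some $b_i\in R$, then $R$ is regular and the $f_i-b_i^p$ are part of a regular system of parameters.
\end{enumerate}
\end{lemma}
\begin{proof}
The ring $R[f^{1/p}]$ is local and finite free over $R$, so in (2) the ring $R$ is regular by flat descent. Let $\n\subseteq R[y]$ be the preimage of its maximal ideal. Then $R[f^{1/p}]$ is regular exactly when the $y_i^p-f_i$ are independent in $\n/\n^2$. In (1) they are, because their differentials in $\Omega_{R[y]}\otimes k(\n)$ are the $-df_i$. In (2) we have $y_i-b_i\in\n$ and $p\in\n$, so $y_i^p-f_i\equiv b_i^p-f_i$ modulo $\n^2$. Hence the $f_i-b_i^p$ are independent in $\m/\m^2$.
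\end{proof}

\subsection{Removable base loci}
The next lemma is the Zariski--Fujita theorem \cite{Fuj83}. We need it over a Noetherian base, so we recall the argument of Ein \cite{Ein00}.

\begin{lemma}\label{lem-ZF}
Let $Y$ be projective over a Noetherian ring $A$. Let $s_1,\dots,s_t$ be sections of a line bundle $H$, with common zero scheme $C$. If $H|_C$ is ample, then some power of $H$ is globally generated.
\end{lemma}
\begin{proof}
For $F$ coherent, $N^i(F)=\bigoplus_{j\ge0}H^i(Y,F\otimes H^j)$ is a graded module over the polynomial ring $A[s]$. We show by descending induction that it is finitely generated for $i\ge1$.

Tensor the Koszul complex of $s$ with $F\otimes H^j$. Its homology sheaves are coherent on $C$, so its hypercohomology vanishes in positive degrees for $j\gg0$. It is the abutment of a spectral sequence with $E_2^{-a,b}=\Tor_a^{A[s]}(N^b(F),A)_j$. By induction the terms with $b>i$ vanish for $j\gg0$. Hence so does $E_2^{0,i}$, which means that $N^i(F)$ is finitely generated.

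Let $x\in C$ be a closed point with ideal $I_x$. The image of $\bigoplus_jH^j\otimes k(x)$ in $N^1(I_x)$ is finitely generated and killed by $s$, so it vanishes in large degrees. Thus $H^j$ has a section not vanishing at $x$ for $j\gg0$. The lemma follows by quasi-compactness.
\end{proof}

\section{Uniform resolution of slices}

\noindent\textbf{Notations}: In this section $(A,\m_A,\kappa)$ is an excellent normal local domain of dimension $d$ with $\operatorname{char}\kappa=p>0$, and $J\subseteq A$ is a nonzero ideal such that $Y=\Bl_J\Spec A$ is normal. We fix a point $\zeta$ of the closed fiber such that $(O,\m,K)=\cO_{Y,\zeta}$ is singular with regular punctured spectrum. Let $Z$ be the closure of $\zeta$ and $I_Z$ its ideal. Put $r=\dim Z$ and $c=\dim O=d-r\ge2$. We assume $r\ge1$. Choose $x\in J$ generating $JO$ and put $B=A[J/x]$, so that $\Spec B$ is an affine neighborhood of $\zeta$. We regard elements of $J^D$ as sections of $J^D\cO_Y$.

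We first choose coordinates along $Z$.

\begin{lemma}\label{lem-coordinates}
There are $D\ge1$ and $\ell_0=x^D,\ell_1,\dots,\ell_r\in J^D$, with no common zero on $Z$, such that the differentials of the functions $\varphi_i=\ell_i/\ell_0\in B$, for $1\le i\le r$, are linearly independent in $\Omega_K$ and in $\Omega_O\otimes k(\q)$ for every prime $\q\subseteq O$ containing $p$.
\end{lemma}
\begin{proof}
We first find $\psi_1,\dots,\psi_r\in B$ with the stated independence. Since $\trdeg_\kappa K=r$, we have $\dim_K\Omega_K\ge r$. So there are $t_1,\dots,t_r\in B$ whose residues are part of a $p$-basis of $K$. Let $a_1,\dots,a_s\in B$ generate $\m$. The ring $\Lambda=\widehat O/p\widehat O$ has a coefficient field containing the $t_i$, so $\Lambda=K[[T_1,\dots,T_s]]/I$ with $T_j\mapsto a_j$.

The derivations $\partial/\partial t_i$, acting on coefficients, and $\partial/\partial T_j$ together define a derivation $\partial\colon K[[T]]\to K[[T]]^{r+s}$. Let $M$ be the quotient of $\Lambda^{r+s}$ by the submodule generated by $\partial(I)$. We get a derivation $\partial\colon\Lambda\to M$. If $(b_1,\dots,b_{r+s})=(t,a)$, then the $\partial b_j$ generate $M$. A prime of $K[[T]]$ of height $h$ is generated by $h$ elements after localizing at it. So for every prime $\q\subseteq\Lambda$,
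\begin{equation}\label{eq-rank}
\dim_{k(\q)}M\otimes k(\q)\ \ge\ r+\dim\Lambda/\q .
\end{equation}

Let $U=(U_{ij})$ be an $r\times(r+s)$ matrix of variables. Let $\Delta\subseteq\Spec\Lambda[U]$ be the constructible set where the $r$ elements $\sum_jU_{ij}\,\partial b_j$ become dependent in the fiber of $M$. By \eqref{eq-rank}, the fiber of $\Delta$ over $\q$ has codimension greater than $\dim\Lambda/\q$. But $\m\Lambda[U]/\q\Lambda[U]$ has height $\dim\Lambda/\q$. So no point of $\Delta$ specializes to $\m\Lambda[U]$, and there is a polynomial $G\in\Lambda[U]$ that vanishes on $\Delta$ and is nonzero modulo $\m$. Multiply it by $\det(U_{ij})_{i,j\le r}$.

The image of $B$ in $K$ is infinite, so there are $v_{ij}\in B$ such that $G(v_{ij}^p)$ is a unit. Put $\psi_i=\sum_jv_{ij}^pb_j$. The elements $\partial\psi_i=\sum_jv_{ij}^p\,\partial b_j$ are independent in every fiber of $M$. Each prime of $O/pO$ lies under a prime of $\Lambda$, so the $d\psi_i$ are independent in each $\Omega_O\otimes k(\q)$. The determinant condition gives independence in $\Omega_K$.

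Now write $\psi_i=s_i/x^k$ with $s_i\in J^k$. The zero set of $x$ on $Z$ has dimension $r-1$. By graded prime avoidance there are $h_1,\dots,h_r\in J^{e}$, for some $e>k$, with no common zero on it. Put $D=pe$ and $\ell_i=h_i^p+x^{D-k}s_i$. Then $\ell_0,\dots,\ell_r$ have no common zero on $Z$, and $\varphi_i=(h_i/x^e)^p+\psi_i$ has the same differential as $\psi_i$ modulo $p$.
\end{proof}

For a power $q$ of $p$, put $B_q=B[\varphi^{1/q}]$ and $O_q=O[\varphi^{1/q}]$. The residues of the $\varphi_i$ are $p$-independent, so $O_q$ is local with maximal ideal $\m O_q$. By (F1), $O_\infty=\varinjlim O_q$ is Noetherian local. Its completion $\widetilde O$ is the generic slice that we will resolve.

\begin{lemma}\label{lem-generic}
The ring $\widetilde O$ is a complete normal local domain of dimension $c$. It is singular, and its punctured spectrum is regular.
\end{lemma}
\begin{proof}
The map $O\to\widetilde O$ is flat and its closed fiber is a field. So $\widetilde O$ is singular of dimension $c$ and has depth at least two. Normality will follow once we show that $\widetilde O$ is regular at each nonmaximal prime.

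First consider primes containing $p$. Let $v_1,\dots,v_r$ be variables, and let $P$ be the completion of $\varinjlim_q O[v^{1/q}]_{(\m,\,v-\varphi)}$. By (F1), $P$ is Noetherian and flat over $O$, and $P/(v-\varphi)=\widetilde O$. The closed fiber of $O\to P$ is the completion of $E=\varinjlim_qK[v^{1/q}]_{(v-\varphi)}$. For $K'/K$ finite and purely inseparable, $E\otimes_KK'$ is a Noetherian local ring and a filtered colimit of regular local rings. It is therefore regular \cite[Tag 07DX]{Stacks}. So the closed fiber is geometrically regular, and $O\to P$ is regular by (F2).

The ring $O_p$ has regular punctured spectrum. At primes containing $p$ this is Lemma \ref{lem-roots}(1), and at the others $O_p$ is \'etale over $O$ because the $\varphi_i$ are units. Hence $P[\varphi^{1/p}]=P\otimes_OO_p$ is regular at all primes not lying over $\m$. Let $\q\subseteq P$ be a nonmaximal prime containing $p$ and $v-\varphi$. It does not lie over $\m$. Since $v_i=(v_i^{1/p})^p$, Lemma \ref{lem-roots}(2) shows that $P_\q/(v-\varphi)$ is regular.

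Now consider primes not containing $p$. Then $O$ has characteristic zero, and $\widehat O$ has a Cohen subring $C$ containing the $\varphi_i$ \cite[IX, \S2]{Bou}. Write $\widehat O=C[[T_1,\dots,T_s]]/I$. Then $\widetilde O=C'[[T]]/I$, where $C'$ is the completion of the discrete valuation ring $\varinjlim_qC[\varphi^{1/q}]$.

Let $\q$ be a prime of $C'[[T]][1/p]$ containing $I$. Choose a maximal ideal $\n$ of $C[[T]][1/p]$ containing its contraction. The field $k(\n)$ is finite and separable over $C[1/p]$, so the gradient with respect to $T$ is injective on $\n/\n^2$. As $\widehat O[1/p]$ is regular, $I_\n$ is generated by elements whose gradients are independent modulo $\n$. They generate $I$ at $\q$, and their gradients are independent modulo $\q$. So they are part of a regular system of parameters of $C'[[T]]_\q$, and $\widetilde O$ is regular at $\q$.
\end{proof}

The next lemma passes from a resolution of a slice to a blow-up of the ambient space. Its exponent depends only on the degrees of the equations.

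\begin{lemma}\label{lem-tube}
Let $(R,\m_R)$ be a complete local domain of dimension $d$, and let $g_1,\dots,g_r$ and $\alpha_1,\dots,\alpha_s$ in $\m_R$ together generate an $\m_R$-primary ideal. Let $F_1,\dots,F_t\in R[T_1,\dots,T_s]$ be forms of degree at most $\delta$ with $F_k(\alpha)\in(g)$. Suppose that the subscheme $S\subseteq\mathbb{P}^{s-1}_{R/(g)}$ defined by the $F_k$ is regular of dimension at most $d-r$ at each closed point. Put
\[\fb=(g)+(\alpha)^{N},\qquad N=\delta+2 .\]
Then the singular points of $\Bl_\fb\Spec R$ in the closed fiber lie in a closed subset of dimension at most $r-1$.
\end{lemma}
\begin{proof}
Embed the blow-up in projective space using the $g_i$ and the monomials $\alpha^\gamma$ of degree $N$. The points of the closed fiber where all monomial coordinates vanish lie in a linear $\mathbb{P}^{r-1}$. At any other point some $\alpha^\gamma$ generates $\fb$. Since $(\alpha^\gamma)^N=\prod_j(\alpha_j^N)^{\gamma_j}$, some $\alpha_j^N$ also generates $\fb$ there. So it suffices to show that, for $e=\alpha_j\ne0$, the chart
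\[R'=R[\alpha_1/e,\dots,\alpha_s/e,\ g_1/e^N,\dots,g_r/e^N]\]
is regular at each maximal ideal $\n$ containing $\m_R$.

In $R'$ we have $g_i\in e^NR'$, and hence
\[F_k(\alpha/e)=e^{-\deg F_k}F_k(\alpha)\in e^{N-\delta}R'=e^2R'.\]
So $\Spec R'/e^2R'$ is a closed subscheme of $S\times\mathbb{A}^r$. As $e^2\in\n^2$, it follows that $\n/\n^2$ has dimension at most $(d-r)+r=d$. By the dimension formula $\dim R'_\n=d$. Thus $R'_\n$ is regular.
\end{proof}

We can now state what we need from this section. The point is that $Q$ and $M$ are independent of $z$ and $\mu$.

\begin{lemma}\label{lem-uniform}
Suppose that $\widetilde O$ has a resolving ideal. Then there are a power $Q$ of $p$, an integer $M$, and a dense open subset $Z^\circ\subseteq Z\cap\Spec B$ with the following property. Let $z\in Z^\circ$ be a closed point and $R=\widehat\cO_{Y,z}$. Let $\mu_1,\dots,\mu_r\in R$ be such that $g_i=\varphi_i-\mu_i^Q$ lies in $\m_R$ for all $i$. Then there is an $\m_R$-primary ideal $\fb$ such that:
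\begin{enumerate}
\item $(g)+I_Z^MR\subseteq\fb\subseteq(g)+I_ZR$;
\item the singular points of $\Bl_\fb\Spec R$ in the closed fiber lie in a closed subset of dimension at most $r-1$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma \ref{lem-generic}, the resolving ideal is primary to the maximal ideal. So it is extended from $O_q$ for some $q$. Write $B_q=B[y]/(y^q-\varphi)$ and choose generators $a_1,\dots,a_s\in I_ZB[y]$ for the ideal in $O_q$. Let $W\subseteq\mathbb{P}^{s-1}_{B_q}$ be the blow-up of $(a)$ in $\Spec B_q$. It is defined by forms $F_k\in B[y][T]$, of degree at most $\delta$ say, with $F_k(a)\in(y^q-\varphi)B[y]$.

Let $W'=W\otimes_{B_q}B_{pq}$. This scheme is obtained from $W$ by adjoining $p$-th roots of the $y_i$, and it is proper over $B$. The scheme $W'\otimes_BO$ is regular, by faithfully flat descent along $O_{pq}\to\widetilde O$. Also $K[\varphi^{1/p}]$ is a field. By excellence there are therefore an integer $M_0$ and an open neighborhood $V$ of $\zeta$ in $\Spec B$ over which
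\[W'\ \text{is regular},\qquad B_p/I_ZB_p\ \text{is regular},\qquad I_Z^{M_0}B_q\subseteq(a)B_q .\]
Put $Z^\circ=Z\cap V$, $Q=pq$, and $M=M_0(\delta+2)$.

Let $z$, $R$ and $\mu$ be as in the statement, so that $\dim R=d$. The map $B\to R$ is regular, so the three properties above persist over $R$. Apply Lemma \ref{lem-roots}(2) to the $r$-dimensional ring $R/I_ZR$, with $f=\varphi$ and $b=\mu^q$. It gives $(g)+I_ZR=\m_R$.

Substituting $y_i=\mu_i^p$ identifies $(R\otimes_BB_q)/(y-\mu^p)$ with $R/(g)$. Let $\alpha_j\in I_ZR$ and $F_k^\mu\in R[T]$ be obtained from $a_j$ and $F_k$ by this substitution. Then
\[F_k^\mu(\alpha)\in(g),\qquad I_Z^{M_0}R\subseteq(g)+(\alpha).\]
The subscheme $S\subseteq\mathbb{P}^{s-1}_{R/(g)}$ defined by the $F_k^\mu$ is the zero scheme of $y-\mu^p$ in $W_R=W\otimes_BR$. Since $W'\otimes_BR$ is regular, Lemma \ref{lem-roots}(2), now with $f=y$ and $b=\mu$, shows that $S$ is regular of codimension $r$ in $W_R$ at each closed point. The scheme $W_R$ is a blow-up of the spectrum of a finite $R$-algebra, so $\dim W_R\le d$. Thus Lemma \ref{lem-tube} applies, and $\fb=(g)+(\alpha)^{\delta+2}$ satisfies (1) and (2).
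\end{proof}

\section{The main result}

Our goal in this section is the following theorem.

\begin{theorem}\label{thm-main}
Let $1\le d\le\infty$. The following are equivalent.
\begin{enumerate}
\item Every normal integral quasi-excellent Noetherian scheme of dimension at most $d$ has a resolving ideal.
\item Every complete Noetherian normal local domain of dimension at most $d$, with positive residue characteristic and regular punctured spectrum, has a resolving ideal.
\end{enumerate}
\end{theorem}

We keep the notation of Section 2, but we now allow $r=0$, in which case we put $\widetilde O=\widehat O$. In both cases $\widetilde O$ is a ring of the kind considered in (2). The first lemma produces hypersurfaces of large degree to which Lemma \ref{lem-uniform} applies. Put $L=J^D\cO_Y$, a very ample line bundle.

\begin{lemma}\label{lem-grid}
Suppose $r\ge1$. Let $Q$ be a power of $p$ and let $Z^\circ\subseteq Z\cap\Spec B$ be open and dense. For all $n\gg0$ there are sections $g_1,\dots,g_r$ of $L^n$ whose common zeros on $Z$ form a finite set $\Gamma\subseteq Z^\circ$, such that for each $z\in\Gamma$ and each $i$,
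\[g_i/\ell_0^n=(\text{unit})\cdot(\varphi_i-\mu_i^Q)\quad\text{for some }\mu_i\in\widehat\cO_{Y,z}.\]
\end{lemma}
\begin{proof}
The map $(\ell_0:\dots:\ell_r)\colon Z\to\mathbb{P}^r_\kappa$ is finite, since $L$ is ample. It sends $(Z\cap\Spec B)\setminus Z^\circ$ into a hypersurface $G=0$ of $\mathbb{A}^r_\kappa$.

We choose monic polynomials $F_1,\dots,F_r\in A[T]$ of degree $n$ with separable reductions. Write $\Lambda_i\subseteq\overline\kappa$ for the set of $Q$-th powers of the roots of $\overline F_i$. We want $G$ to have no zero on $\Lambda_1\times\dots\times\Lambda_r$. Suppose that $G(\lambda_1,\dots,\lambda_{i-1},T_i,\dots,T_r)\ne0$ for all $\lambda_j\in\Lambda_j$ with $j<i$. To keep this true at the next step, $\Lambda_i$ must avoid at most $n^{i-1}\deg G$ elements of $\overline\kappa$. If $\kappa$ is infinite, we can do this with $\overline F_i$ split over $\kappa$. If $\kappa$ is finite, we can do it with $\overline F_i$ irreducible, because the number of monic irreducible polynomials of degree $n$ grows exponentially in $n$.

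Let $P_i$ be the characteristic polynomial of $T^Q$ on $A[T]/(F_i)$. Its reduction is separable, with set of roots $\Lambda_i$. Put $g_i=\ell_0^nP_i(\ell_i/\ell_0)$. Where $\ell_0$ vanishes we have $g_i=\ell_i^n$, so the $g_i$ have no common zero on $Z$ there. Hence $\Gamma$ is the preimage of $\Lambda_1\times\dots\times\Lambda_r$, a finite subset of $Z^\circ$.

At $z\in\Gamma$, the residue of $\varphi_i$ is the $Q$-th power of a root of $\overline F_i$. This root lies in $k(z)$, because either $\overline F_i$ is split or $k(z)$ is finite. By Hensel's lemma it lifts to a root $\mu_i\in\widehat\cO_{Y,z}$ of $F_i$. Then $P_i(\mu_i^Q)=0$. By separability, $P_i(\varphi_i)$ is a unit times $\varphi_i-\mu_i^Q$.
\end{proof}

We now remove the point $\zeta$ from the singular locus, at the cost of new singular points of larger codimension.

\begin{proposition}\label{prop-step}
Suppose that $\widetilde O$ has a resolving ideal. Then there are $m\ge1$ and an ideal $J'\subseteq J^m$, with $J^m/J'$ of finite length, such that $Y'=\Bl_{J'}\Spec A$ is normal and has the following property. Every singular point of $Y'$ of codimension at most $c$ in the closed fiber has a neighborhood that the birational map $Y'\dashrightarrow Y$ identifies with an open subset of $Y\setminus Z$.
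\end{proposition}
\begin{proof}
Suppose first that $r\ge1$. Take $Q$, $M$ and $Z^\circ$ from Lemma \ref{lem-uniform}. Choose $n$ so large that Lemma \ref{lem-grid} applies and $I_Z^M\otimes L^{n-1}$ is globally generated. This is where we use that $M$ is independent of $n$. Let $g_1,\dots,g_r$ and $\Gamma$ be given by Lemma \ref{lem-grid}.

For each $z\in\Gamma$, Lemma \ref{lem-uniform} gives an ideal of finite colength in $\widehat\cO_{Y,z}$. Together these define an ideal sheaf $\fb\subseteq\cO_Y$ with zero set $\Gamma$. Let $Y_1$ be the normalization of $\Bl_\fb Y$, and put
\[L_1=\fb\cO_{Y_1}\otimes L^n .\]
Blowing up commutes with completion and normalization is finite. So the singular points of $Y_1$ over $\Gamma$ lie in a closed set of dimension at most $r-1$, and
\begin{equation}\label{eq-over-gamma}
\text{every singular point of $Y_1$ over $\Gamma$ has codimension greater than $c$.}
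\end{equation}

By Lemma \ref{lem-uniform}(1), the $g_i$ and the global sections of $I_Z^M\otimes L^n$ define sections of $L_1$. Their common zeros lie over $\Gamma$. The bundle $L_1$ is ample on any closed subscheme supported over $\Gamma$, because $\fb\cO_{Y_1}$ is ample relative to $Y$. By Lemma \ref{lem-ZF}, some power of $L_1$ is globally generated. Taking the Stein factorization, we get a morphism
\[\rho\colon Y_1\to Y',\qquad \rho_*\cO_{Y_1}=\cO_{Y'},\]
where $Y'$ is normal and projective over $A$, and a power of $L_1$ is the pullback of an ample bundle. Over the punctured spectrum of $A$ we have $Y_1=Y$ and $L_1=L^n$, so $\rho$ is an isomorphism there.

Let $Z_1\subseteq Y_1$ be the closure of $Z\setminus\Gamma$. We claim that every integral curve $C$ in the closed fiber that is contracted by $\rho$ lies in $Z_1$. Such a curve has $L_1\cdot C=0$, so its image in $Y$ is not a point. Suppose its image is not contained in $Z$. Then some section of $I_Z^M\otimes L^{n-1}$ does not vanish identically on that image. It gives a section of $L_1\otimes L^{-1}$ that is nonzero on $C$. Hence $L_1\cdot C\ge L\cdot C>0$, a contradiction. This proves the claim. Thus $\rho$ is finite over $Y'\setminus\rho(Z_1)$, and so it is an isomorphism there.

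Near each point of $\Gamma$ we have $(g)\subseteq\fb\subseteq(g)+I_Z$, and the $g_i$ have no other common zero on $Z$. So the $r$ sections $g_1,\dots,g_r$ generate $L_1|_{Z_1}$. Therefore $L_1^r\cdot Z_1=0$, and $\dim\rho(Z_1)\le r-1$. All points of $\rho(Z_1)$ thus have codimension greater than $c$ in $Y'$. Together with \eqref{eq-over-gamma}, this proves the assertion about singular points.

If $r=0$, the resolving ideal of $\widehat O$ defines an ideal sheaf $\fb$ with zero set $\{\zeta\}$. Put $Y'=Y_1=\Bl_\fb Y$ and $L=J\cO_Y$, take $D=1$, and choose $n$ so that $L_1=\fb\cO_{Y_1}\otimes L^n$ is ample. Then $Y'$ is regular over $\zeta$ and equals $Y$ elsewhere, so the assertion holds in this case too.

It remains to find $J'$. In both cases $L_1$ is the ideal sheaf $\fb J^{Dn}\cO_{Y_1}$. For $j$ large and divisible, put $m=Dnj$ and $J'=H^0(Y_1,L_1^j)$. Since $Y$ is normal,
\[J'\subseteq H^0(Y,J^m\cO_Y)=J^m,\]
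with equality on the punctured spectrum. The sections in $J'$ embed $Y'$ in a projective space over $A$, so $Y'=\Bl_{J'}\Spec A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Complete local rings are excellent, so (1) implies (2). Assume (2).

We first treat the local case. Let $A$ be an excellent normal local domain of dimension at most $d$ and positive residue characteristic. Let $J\ne0$ be an ideal such that $Y=\Bl_J\Spec A$ is normal, and regular outside the closed fiber. We claim that for some $m$ there is an ideal $J'\subseteq J^m$ of finite colength in $J^m$ whose blow-up is regular.

Suppose $Y$ is singular, and let $c$ be the least codimension of a singular point. The singular points of codimension $c$ are generic points of the closed set $\Sing Y$, so there are finitely many. Let $\zeta$ be one of them. The punctured spectrum of $\cO_{Y,\zeta}$ is regular, so (2) allows us to apply Proposition \ref{prop-step}. The new blow-up is normal and agrees with $Y$ outside the closed fiber. It has no singular points of codimension less than $c$, and it has fewer singular points of codimension $c$ than $Y$. Since $c\le\dim A$, finitely many repetitions prove the claim.

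Now let $X$ be as in (1). Call a nonzero coherent ideal $J$ \emph{admissible} if $V(J)\subseteq\Sing X$, the scheme $\Bl_JX$ is normal, and $\Bl_JX$ is regular at all points of residue characteristic zero. Such ideals exist. Indeed, by \cite[Theorem 1.2.1]{Tem12}, the scheme $X\otimes\mathbb{Q}$ becomes regular after a sequence of blow-ups with centers over its singular locus. This sequence is a single blow-up with center in the singular locus \cite[Tag 080B]{Stacks}. Take the schematic closure of this center in $X$, blow it up, and normalize.

For $J$ admissible, let $T(J)\subseteq\Sing X$ be the image of the singular locus of $\Bl_JX$. It is closed, so we may choose $J$ with $T(J)$ minimal. Suppose $T(J)$ is nonempty, and let $\eta$ be a generic point of it. Then $A=\cO_{X,\eta}$ has positive residue characteristic, and the local claim applies to $J_\eta$. It gives an ideal $J'\subseteq J_\eta^m$ with regular blow-up. With $\iota\colon\Spec A\to X$ the natural map, put
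\[J''=\ker\bigl(J^m\to\iota_*(J_\eta^m/J')\bigr).\]
This coherent ideal has stalk $J'$ at $\eta$ and equals $J^m$ outside $\overline{\{\eta\}}$. The set $\overline{\{\eta\}}$ lies in $T(J)$ and has no points of residue characteristic zero. So the normalization of $\Bl_{J''}X$ is the blow-up of an admissible ideal $J'''$, and $T(J''')\subseteq T(J)\setminus\{\eta\}$. This contradicts minimality. Hence $T(J)$ is empty and $J$ is a resolving ideal.
\end{proof}

\begin{remark}\label{rem-which}
For a given $X$, the proof uses (2) only for the rings $\widetilde O$ attached to normal blow-ups of the local rings of $X$. These have dimension at most $\dim X$, and they have the same characteristic as $X$.
\end{remark}

\section{Applications}

We first return to Grothendieck's conjecture for reduced schemes, and to regular integral models.

\begin{corollary}\label{cor-reduced}
Assume condition (2) of Theorem \ref{thm-main}.
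\begin{enumerate}
\item Every reduced quasi-excellent Noetherian scheme $X$ of dimension at most $d$ has a projective birational morphism $X'\to X$, with $X'$ regular, that is an isomorphism over the regular locus.
\item Let $R$ be an excellent Dedekind domain with fraction field $F$. Every regular projective $F$-variety of dimension less than $d$ is the generic fiber of a regular projective flat $R$-scheme.
\end{enumerate}
\end{corollary}
\begin{proof}
The normalization of $X$ is finite and is an isomorphism over the regular locus. Blowing up a resolving ideal on each of its components proves the first assertion. For the second, apply the first to the closure of the variety in a projective space over $R$.
\end{proof}

For varieties, the hypothesis is needed only for singularities that are themselves algebraic. Here a variety is an integral separated scheme of finite type over a field.

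\begin{corollary}\label{cor-varieties}
Fix a prime $p$ and $d\ge1$. Suppose that every normal affine variety of dimension at most $d$ with exactly one singular point, over any field of characteristic $p$, has a resolving ideal. Then so does every normal variety of dimension at most $d$ over any field of characteristic $p$.
\end{corollary}
\begin{proof}
Let $X$ be a normal variety over $k$, and let $\widetilde O$ be one of the rings in Remark \ref{rem-which}. If $r=0$, put $O_\infty=O$. If $r\ge1$, the map $Z\to\mathbb{P}^r_\kappa$ given by $\ell_0,\dots,\ell_r$ is finite and surjective. So the residues of the $\varphi_i$ are algebraically independent over $k$, and
\[O_\infty=O\otimes_{k(\varphi)}k(\varphi_1^{1/p^\infty},\dots,\varphi_r^{1/p^\infty}).\]
In both cases $O_\infty$ is essentially of finite type over a field and has completion $\widetilde O$. By flat descent it is normal with regular punctured spectrum.

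Enlarge the ground field by lifts of a transcendence basis of the residue field. Then $O_\infty$ is the local ring of a closed point on an affine variety of dimension $c\le d$. After shrinking, this variety is normal and has no other singular point. By hypothesis it has a resolving ideal. Since $O_\infty\to\widetilde O$ is regular, this ideal extends to a resolving ideal of $\widetilde O$. Now apply Remark \ref{rem-which}.
\end{proof}

Finally we consider the first open dimension. Besides Theorem \ref{thm-CP}, we use principalization on threefolds \cite[Section 4]{CP08}: a nonzero ideal on a regular excellent integral scheme of dimension three becomes invertible after finitely many blow-ups in regular centers lying over its zero set.

\begin{corollary}\label{cor-four}
Suppose that every four-dimensional complete Noetherian normal local domain with positive residue characteristic and regular punctured spectrum has a resolving ideal. Then every reduced quasi-excellent Noetherian scheme of dimension four has a projective resolution that is an isomorphism over its regular locus.
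\end{corollary}
\begin{proof}
By Corollary \ref{cor-reduced}, it suffices to find a resolving ideal for $S=\Spec R$, where $R$ is a singular complete normal local domain of dimension two or three with regular punctured spectrum $U$. In dimension two, $S$ is resolved by finitely many normalized blow-ups of singular closed points \cite{Lip78}. Their composite is the blow-up of an ideal primary to the maximal ideal.

In dimension three, let $S'\to S$ be given by Theorem \ref{thm-CP}. It is an isomorphism over $U$, so there is an ideal $I$ with $V(I)\cap U=\emptyset$ such that $\Bl_IS\to S$ factors through $S'$ \cite[Tag 081T]{Stacks}. Principalize $I\cO_{S'}$. This gives a regular scheme $S''=\Bl_{I'}S'$, where $V(I')$ lies over the closed point, and $S''\to S'$ factors through $\Bl_IS$. By the universal property of blowing up, $S''$ is also the blow-up of $\Bl_IS$ along the inverse image of $I'$. So $S''\to S$ is a composite of two blow-ups with centers over the closed point. It is therefore the blow-up of a single ideal primary to the maximal ideal \cite[Tag 080B]{Stacks}.
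\end{proof}

\end{document}
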